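# Finiteness and index theorems for connections on nonarchimedean spaces of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a vector bundle with integrable connection on a smooth quasi-compact separated dagger space over a nonarchimedean field of characteristic $0$. We prove that the Hausdorff quotient of its de Rham cohomology is finite-dimensional, with no assumption on Frobenius structures, solvability or Liouville numbers. To do so we construct a variant of de Rham cohomology which is always finite-dimensional, satisfies an index formula, and agrees with the usual cohomology whenever the latter is finite-dimensional. We also prove finiteness of the usual cohomology in residue characteristic $0$, and for almost all Kummer twists in residue characteristic $p$.

## Introduction

The index problem for $p$-adic differential equations goes back to Dwork, who asked in 1968 whether an ordinary differential operator with polynomial coefficients has finite cokernel on the functions on an open disc (see the introduction to part III of [CM]). Robba [Ro] related the index to radii of convergence. Christol and Mebkhout [CM] identified the obstruction to finiteness, namely the presence of $p$-adic Liouville numbers among the exponents. This obstruction really occurs: if $\alpha\in\mathbb Z_p\setminus\mathbb Z$ is exponentially well approximated by integers, then $x\,d/dx+\alpha$ has infinite-dimensional cokernel on the overconvergent functions on the unit circle.

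On curves the picture is now rather complete. Kedlaya [K15] describes the local and global structure of an arbitrary connection. Poineau and Pulita [PP] give exact conditions for finiteness of cohomology, with an index formula under further conditions on the exponents.

The introduction of [K15] points to higher dimensions as the natural next step. There, finiteness is known for constant coefficients, by Berthelot [Bt], Mebkhout [Me] and Grosse-Klönne [G2], and for overconvergent $F$-isocrystals, by Kedlaya [K06]. Exponents of modules satisfying the Robba condition on polyannuli have been studied by Gachet and Wang (see [Wa]). Over a discretely valued field of residue characteristic $0$, Rączka [Rc] proves finiteness for holonomic $\mathcal D$-modules without overconvergence. He expects an overconvergent analogue, and expects discreteness to be unnecessary. We know of no published finiteness or index theorem for a general $p$-adic connection in dimension greater than $1$.

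This paper proves such theorems. Here are the main results.

- For every connection on a smooth quasi-compact separated dagger space, the Hausdorff quotient of de Rham cohomology is finite-dimensional. Failure to be Hausdorff is thus the only obstruction to finiteness. See Theorem 4.1.2.
- Every such connection has finite-dimensional *asymptotic cohomology*, defined over a field extension by means of an ultrafilter. It is the base extension of de Rham cohomology whenever that is finite-dimensional. See §1.1 and Theorem 4.1.2.
- To a connection on a smooth closed subspace of a polyannulus we attach a discrete multiset of points in the space of logarithmic radii. The index over a convex region is, up to sign, the number of these points in the region. This holds always for asymptotic cohomology, and for de Rham cohomology whenever the index exists. See Theorem 3.3.2.
- In the same setting, for almost every Kummer twist with exponents in $\mathbb Z_p$, de Rham cohomology is finite-dimensional and concentrated in the middle degree. See Theorem 3.3.3.
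- For an algebraic connection, finiteness of de Rham cohomology follows from the non-Liouville condition for finitely many *ordinary* differential equations. Hence the non-Liouville property for equations over $\overline{\mathbb Q}(x)$ would imply finiteness in all dimensions. See §4.2.

The two kinds of residue characteristic are treated together as far as possible. In residue characteristic $0$ there is no Liouville obstruction, and we obtain finiteness of de Rham cohomology outright. For connections, this confirms the overconvergent statement expected in [Rc], without discreteness.

The method uses neither alterations nor fibrations in curves. We twist the connection by an exponential which is trivial on the region of interest and dominant near the boundary of a larger region, in the manner of Witten [Wi]. The Mellin transform then becomes a difference module of finite rank on the unit polydisc. This is an analytic counterpart of the algebraic Mellin transform of Loeser and Sabbah [LS], and the vanishing theorem parallels that of Gabber and Loeser [GL]. We study this module as a cocycle over the translation action of $\mathbb Z^d$. The ideas borrowed here are the multiplicative ergodic theorem as proved by Raghunathan [Ra], uniform upper bounds as in Furman [Fu], and the avalanche principle of Goldstein and Schlag [GS]. The main new estimate is Proposition 2.3.2: at any given scale, Liouville phenomena occur at only finitely many places along a line. The final computation with cones is in the spirit of the coherent-constructible correspondence [FLTZ].

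We do not prove the non-Liouville property over $\overline{\mathbb Q}(x)$. Also, our index formula is in terms of Lyapunov exponents, and we do not translate it into radii of convergence in dimension greater than $1$.

## 1. Preliminaries

We start with three independent pieces of background, and with notation used throughout.

**Notation 1.0.1.** Let $K$ be a field of characteristic $0$, complete for a nontrivial nonarchimedean absolute value, with residue characteristic $p\ge0$. If $p>0$, normalize $|p|=1/p$. Put $\Gamma=\mathbb Q\log|K^\times|$ and $\Lambda=K\langle s_1,\dots,s_d\rangle$. Vectors and matrices carry the supremum norm. For $Q\subset\mathbb R^d$ compact and convex, put $h_Q(\xi)=\max_{\omega\in Q}\langle\omega,\xi\rangle$. Analytic spaces are those of Berkovich [Be], and connections are integrable. Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers.

### 1.1. Asymptotic cohomology

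The following construction is modelled on Robinson's asymptotic fields [LR].

**Definition 1.1.1.** The *rate* of a sequence $(b_N)$ in a $K$-Banach space $B$ is $\lim_{\mathcal U}N^{-1}\log|b_N|$. Let $B^\natural$ be the space of sequences of rate $\le0$ modulo those of rate $<0$. Then $K^\natural$ is a field containing $K$, and $B\mapsto B^\natural$ is an additive functor to $K^\natural$-vector spaces. For $B$ finite-dimensional, $B^\natural=B\otimes_KK^\natural$.

A *Banach system* is a sequence $C=(C_1\to C_2\to\cdots)$ of complexes of Banach spaces, in a fixed finite range of degrees, with all maps continuous. Morphisms are allowed to involve reindexing. Put
$$H^i(C)=H^i(\varinjlim C_l),\qquad H^i_\natural(C)=H^i(\varinjlim C_l^\natural).$$
We call $H^i_\natural$ the *asymptotic cohomology*. Let $\overline H{}^i(C)$ be the space of cocycles modulo the closure of the coboundaries, for the locally convex inductive limit topology.

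**Lemma 1.1.2.**

(a) A morphism inducing an isomorphism on $H^*$ induces an isomorphism on $H^*_\natural$.

(b) If $H^*(C)$ is finite-dimensional, then $H^*_\natural(C)=H^*(C)\otimes_KK^\natural$.

(c) We have $\dim_K\overline H{}^i(C)\le\dim_{K^\natural}H^i_\natural(C)$ whenever the right side is finite.

*Proof.* For (a), pass to the cone and assume $H^*(C)=0$. Let $Z$ be the Banach space of cocycles in $C_l^i$. For $l'\ge l$, the pairs $(z,w)\in Z\times C_{l'}^{i-1}$ with $z=dw$ in $C_{l'}$ form a Banach space. The images of these spaces cover $Z$. By Baire's theorem and the open mapping theorem, there is a single $l'$ at which every $z\in Z$ has a primitive of norm $O(|z|)$.

Now let $(b_N)$ represent a cocycle of $\varinjlim C_l^\natural$. After increasing $l$, the sequence $(db_N)$ has negative rate. Increasing $l$ again, we get $db_N=dw_N$ with $(w_N)$ of negative rate. Then $b_N-w_N$ is a true cocycle, and at a later stage it has a primitive of rate $\le0$. This proves (a).

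For (b), apply (a) to a map $H^*(C)\to C$ given by representative cocycles.

For (c), take cocycles $z_1,\dots,z_e$ which are independent in $\overline H{}^i(C)$. For each large $l$, the distance from $\sum c_jz_j$ to $dC_l^{i-1}$ is a norm on $K^e$, so it is equivalent to $\max|c_j|$. Thus a sequence $\sum c_{j,N}z_j-dw_N$ has negative rate only if every $(c_{j,N})$ does. Hence the $z_j$ are independent in $H^i_\natural(C)$. ∎

### 1.2. A lemma on weighted chains

**Hypothesis 1.2.1.** Throughout §1.2, fix $\lambda_1,\dots,\lambda_r\in\mathbb R^d$, a compact convex set $P\subset\mathbb R^d$, and a $K$-vector space $V$ of dimension $r$. Fix a family $\nu=(\|\cdot\|_\xi)_{\xi\in\mathbb R^d}$ of norms on $V$ such that, for some constant $C$,
$$\|v\|_\xi\le e^{C(1+|\xi-\xi'|)}\|v\|_{\xi'}.$$

**Definition 1.2.2.** The hyperplanes $\langle\lambda_i-\lambda_l,\xi\rangle=0$, for $\lambda_i\ne\lambda_l$, divide $\mathbb R^d$ into closed *chambers*. Cut further along the hyperplanes $\xi_j\in\mathbb Z$ and take the barycentric subdivision. By a *cone* we mean a closed convex cone which is a subcomplex of this triangulation; $\mathbb R^d$ itself is one. Choose a point $\xi_c$ in each simplex $c$.

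For a cone $\tau$ and a compact convex set $Q$, consider the infinite chains $\sum v_c\,c$ on $\tau$, with $v_c\in V$ and
$$\|v_c\|_{\xi_c}e^{h_Q(\xi_c)}\to0.$$
They form a Banach complex for the supremum of these quantities. Letting $Q$ shrink through neighborhoods of $P$ gives a Banach system. Denote its homology by $H_a(\tau,\nu,P)$ and its asymptotic homology by $H_a^\natural(\tau,\nu,P)$.

A basis $\mathbf v$ of $V$ defines *model norms*
$$\Big\|\sum a_iv_i\Big\|_\xi^{\mathbf v}=\max_i|a_i|e^{\langle\lambda_i,\xi\rangle}.$$
Put $D_\xi(\mathbf v)=\sup_{v\neq0}\big|\log(\|v\|_\xi/\|v\|_\xi^{\mathbf v})\big|$. We say that $\nu$ is *split* on $\tau$ if $D_\xi(\mathbf v)=o(|\xi|)$ on $\tau$ for some $\mathbf v$. We say that it is *asymptotically split* on $\tau$ if there are $t>0$ and bases $\mathbf v_N$ with
$$\lim_{\mathcal U}N^{-1}\sup\{D_\xi(\mathbf v_N):\xi\in\tau,\ |\xi|\le tN\}=0.$$
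The first condition implies the second.

**Lemma 1.2.3.** If $\nu$ is split on $\tau$, then $H_a(\tau,\nu,P)=0$ for $a>0$, and
$$\dim H_0(\tau,\nu,P)=\#\{i:\langle\lambda_i,\cdot\rangle+h_P\ge0\text{ on }\tau\}.$$
If $\nu$ is asymptotically split on $\tau$, the same holds for $H^\natural_a$.

*Proof.* We first treat model norms, for which we may assume $r=1$. The function $w=\langle\lambda_1,\cdot\rangle+h_Q$ is sublinear.

Order the vertices, so that integral simplicial chains form a subcomplex of the singular chains. The quotient is acyclic on every subcomplex of the triangulation. Induction on the degree therefore gives a chain retraction $\pi$ from singular to simplicial chains which preserves every subcomplex. In particular, $\pi$ moves supports by a bounded distance.

Suppose $w\ge0$ on $\tau$. Send a simplex to the image under $\pi$ of its cone with apex $0$. This operator has integer coefficients, and $w(t\xi)\le w(\xi)$ for $0\le t\le1$, so it is bounded. It shows that the augmentation to $K$ is a homotopy equivalence.

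Suppose instead that $w(\xi_0)<0$ for some $\xi_0\in\tau$. Send $c$ to the sum, over $l\ge0$, of the images under $\pi$ of the prisms between $c+l\xi_0$ and $c+(l+1)\xi_0$. Since $w(\xi+l\xi_0)\le w(\xi)+lw(\xi_0)$, this sum converges and defines a bounded contraction.

If $\langle\lambda_1,\cdot\rangle+h_P\geq0$ on $\tau$, the first case applies to every $Q\supseteq P$. Otherwise the second applies to all small $Q$. This settles model norms.

If $Q'$ lies in the interior of $Q$, then $h_{Q'}(\xi)\le h_Q(\xi)-\epsilon|\xi|$ for some $\epsilon>0$. Hence in the split case, the Banach system is isomorphic to the model one.

The same inequality shows that a sequence of chains of rate $\le0$ for $Q$, supported in $|\xi|\ge t'N$ for some $t'>0$, has negative rate for $Q'$. In the asymptotically split case, truncate the $N$-th chain to $|\xi_c|\le tN/2$ and take coordinates in $\mathbf v_N$. This commutes with the boundary up to chains of the type just described. It therefore gives an isomorphism of $\varinjlim(\cdot)^\natural$ with its model analogue, whose inverse is defined in the same way. ∎

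**Corollary 1.2.4.** If $\nu$ is asymptotically split on every chamber, then $H^\natural_*(\mathbb R^d,\nu,P)$ is finite-dimensional, with Euler characteristic $\#\{i:-\lambda_i\in P\}$. If $\nu$ is split on every chamber, then $H_*(\mathbb R^d,\nu,P)$ is finite-dimensional.

*Proof.* The Mayer–Vietoris resolution for the covering by chambers is split exact simplex by simplex. Lemma 1.2.3 applies to each intersection of chambers. This gives finiteness, and shows that the Euler characteristic is the same as for model norms. For those, apply Lemma 1.2.3 to $\tau=\mathbb R^d$, noting that $\langle\lambda,\cdot\rangle+h_P\ge0$ everywhere if and only if $-\lambda\in P$. ∎

### 1.3. A lemma on critical values

**Lemma 1.3.1.** Let $y_1,\dots,y_e$ be units on a strictly affinoid space $Y$. There is a countable subgroup $\Gamma_0\subset\mathbb R$ with the following property. If the numbers $\log|y_i(z)|$ are linearly independent in $\mathbb R/\mathbb Q\Gamma_0$, then the $dy_i$ are linearly independent at $z$.

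*Proof.* The data involve finitely many power series, so they descend to a complete, nontrivially valued subfield with countable value group. Replace $K$ by this subfield and put $\Gamma_0=\log|K^\times|$.

Let $W$ be the reduced Zariski closure of $z$. In characteristic $0$, the space $W$ is quasi-smooth at $z$, and $y:W\to\mathbb G_m^e$ has constant rank $\rho$ near $z$. By the constant rank theorem, applied after making $z$ rational, the fibre over $\eta=y(z)$ has dimension at least $\dim W-\rho$.

Recall that the dimension of a space is the maximum over its points of the sum of the residual transcendence degree and the relative rational rank [Be, §9.1]. This sum is additive in towers and equals $e$ at $\eta$. Thus $\dim W\ge e+\dim W-\rho$, so $\rho=e$. ∎

## 2. Difference modules over the unit polydisc

We next study the growth of the transition matrices of a difference module in $d$ variables. The goal is to verify the hypotheses of Corollary 1.2.4.

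**Hypothesis 2.0.1.** Throughout §2, fix a *cocycle*: matrices $A_m\in\mathrm{GL}_r(\Lambda)$, for $m\in\mathbb Z^d$, with
$$A_{m+m'}(s)=A_{m'}(s+m)A_m(s).$$
Equivalently, the semilinear operators $(\varphi_mv)(s)=A_m(s-m)v(s-m)$ define an action of $\mathbb Z^d$ on $\Lambda^r$. The Gauss norm of $A_m^{\pm1}$ is at most $e^{C|m|}$ for some $C$.

**Remark 2.0.2.** Any $A\in\mathrm{GL}_r(K)$ can be diagonalized by multiplying on both sides by isometries (Smith normal form). If the diagonal entries satisfy $|a_1|\ge\dots\ge|a_r|$, then $|\wedge^jA|=|a_1\cdots a_j|$. Hence $\log|\wedge^jA|$ is concave in $j$, and
$$|\wedge^2(\wedge^jA)|=|\wedge^{j-1}A|\,|\wedge^{j+1}A|\qquad(0<j<r).$$

### 2.1. Lyapunov vectors

**Proposition 2.1.1.** There is a unique multiset $\lambda_1,\dots,\lambda_r\in\mathbb R^d$ with the following property. Let $L_j(m)$ be the sum of the $j$ largest of the numbers $\langle\lambda_i,m\rangle$. Then
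$$L_j(m)\le u_j(m):=\sup_{a\in\mathbb Z^d}\log|\wedge^jA_m(a)|\le L_j(m)+o(|m|).$$
Moreover, $\log|\det A_m|=L_r(m)$ everywhere on the unit polydisc.

*Proof.* The function $u_j$ is subadditive and Lipschitz. Hence $\lim_l u_j(lm)/l=\inf_l u_j(lm)/l$ exists and approximates $u_j$ to within $o(|m|)$. We must identify this limit.

If $p=0$, put $q=1$; then $u_j(m)$ is the logarithm of the Gauss norm, as $\mathbb Z^d$ is Zariski dense over the residue field. If $p>0$, let $q$ be a power of $p$. Define $u_j^{(q)}$ using the supremum norm on the union of the closed polydiscs of radius $|q|$ about the points of $\mathbb Z^d$. Only finitely many distinct polydiscs occur. The identity
$$A_m(s+a)=A_a(s+m)A_m(s)A_a(s)^{-1}\tag{2.1.1.1}$$
shows that using just the one about $0$ changes $u_j^{(q)}$ by a bounded amount.

Let $F$ be the completion of $\operatorname{Frac}\Lambda$ for the Gauss norm of radius $|q|$. The group $q\mathbb Z^d$ acts on $F$ by isometries. Let $\varphi$ be one of the $d$ generators of its action on $F^r$. By the slope decomposition over a complete inversive difference field [K10, §14.4], $F^r$ is a direct sum of $\varphi$-stable subspaces, on each of which $|\varphi^lv|=e^{cl+o(|l|)}|v|$ uniformly as $l\to\pm\infty$, with distinct constants $c$. The other generators preserve this decomposition.

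Repeating with each generator, we obtain $F^r=\bigoplus V_\lambda$ with
$$|\varphi_mv|=e^{\langle\lambda,m\rangle+o(|m|)}|v|\qquad(v\in V_\lambda,\ m\in q\mathbb Z^d).$$
So $\lim_l u_j^{(q)}(lm)/l$ has the asserted form, for vectors $\lambda_i^{(q)}$ bounded independently of $q$. This finishes the case $p=0$.

If $p>0$, then $u_j^{(q)}$ decreases to $u_j$ as $q\to\infty$. Since the limits in $l$ are infima, they decrease as well to the limit for $u_j$. Take a limit point of the $\lambda_i^{(q)}$.

Uniqueness is clear. Finally, $\det A_m$ is a unit of $\Lambda$, so it has constant absolute value, whose logarithm is additive in $m$. ∎

**Definition 2.1.2.** We call the $\lambda_i$ the *Lyapunov vectors*. For $a,b\in\mathbb Z^d$, define the *defect*
$$\Delta(a,b)=\max_{0\le j\le r}\big(L_j(b-a)-\log|\wedge^jA_{b-a}(a)|\big)\ge0.$$

**Remark 2.1.3.** Fix $\theta\in\mathbb Z^d$. Call $j\in\{1,\dots,r-1\}$ a *gap index* if
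$$\gamma=2L_j(\theta)-L_{j-1}(\theta)-L_{j+1}(\theta)>0.$$
When $b-a\in\mathbb Z_{\geq0}\theta$, concavity shows that only $j=0$ and the gap indices are needed to compute $\Delta(a,b)$. For a gap index, put $B_k=\wedge^jA_{k\theta}$ and $L=L_j(\theta)$. Uniformly on $\mathbb Z^d$, as $k\to+\infty$,
$$|B_k|\le e^{kL+o(k)},\qquad|\wedge^2B_k|\le e^{k(2L-\gamma)+o(k)}.\tag{2.1.3.1}$$

We will use the following ultrametric form of the avalanche principle.

**Lemma 2.1.4.** For square matrices $X,Y,Z$ over $K$,
$$|XY|\,|YZ|\le\max\{|XYZ|\,|Y|,\ |X|\,|\wedge^2Y|\,|Z|\}.$$

*Proof.* Let $x$ be a row of $X$ and $z$ a column of $Z$. Let $e$ be a standard row vector and $e'$ a standard column vector. Then
$$(xYz)(eYe')-(xYe')(eYz)=(x\wedge e)(\wedge^2Y)(z\wedge e').$$ ∎

### 2.2. Growth along a line: residue characteristic $0$

**Proposition 2.2.1.** If $p=0$, then $\Delta(0,k\theta)=o(k)$ as $k\to+\infty$, for every $\theta\in\mathbb Z^d$.

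*Proof.* Fix a gap index and $0<\epsilon<\gamma/3$. Choose $N$ so that, on $\mathbb Z^d$,
$$|B_N|\le e^{N(L+\epsilon)},\qquad|\wedge^2B_N|\le e^{N(2L-\gamma+\epsilon)}.$$
Some entry of $B_{2N}$ has Gauss norm at least $e^{2NL}$. After rescaling, it reduces to a nonzero polynomial. Choose a point of $\mathbb Z^d$ where this polynomial does not vanish, and move far enough from it in the direction $N\theta$. We obtain $a$ with $|B_{2N}(a+lN\theta)|\ge e^{2NL}$ for all $l\ge0$.

Put $Z_l=B_{lN}(a)$. We claim that $|Z_{l+1}|\ge e^{N(L-\epsilon)}|Z_l|$ for $l\ge1$. This is clear for $l=1$. For $l\ge2$, apply Lemma 2.1.4 with
$$X=B_N(a+lN\theta),\qquad Y=B_N(a+(l-1)N\theta),\qquad Z=Z_{l-1}.$$
The left side is at least $e^{2NL}|Z_l|$. By induction, the second term on the right is at most $e^{N(2L-\gamma+3\epsilon)}|Z_l|$, which is smaller. Thus $|Z_{l+1}|\,|Y|\ge e^{2NL}|Z_l|$, proving the claim.

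By (2.1.1.1), we get $\liminf k^{-1}\log|B_k(0)|\ge L-\epsilon$. Now let $\epsilon\to0$. ∎

### 2.3. Growth along a line: residue characteristic $p>0$

When $p>0$, Proposition 2.2.1 can fail. We show that the failure is confined to finitely many places at each scale. Throughout §2.3, assume $p>0$ and fix $\theta\in\mathbb Z^d$.

**Lemma 2.3.1.** For all $j$ and all $k\ge1$, we have $\sup_{t\in\mathbb Z_p}|\wedge^jA_{k\theta}(t\theta)|\ge e^{kL_j(\theta)}$.

*Proof.* For $\sigma\in\mathbb Z_p^d$, put
$$G_k(\sigma)=k^{-1}\sup_{t\in\mathbb Z_p}\log|\wedge^jA_{k\theta}(\sigma+t\theta)|.$$
These functions are continuous. By subadditivity they converge to $G=\inf_kG_k$, monotonically along powers of $2$. The function $G$ is upper semicontinuous, and it is $\mathbb Z^d$-invariant by (2.1.1.1). Since every $\mathbb Z^d$-orbit is dense, $G$ is constant. By Dini's theorem, the convergence along powers of $2$ is uniform, so the constant is $L_j(\theta)$. ∎

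**Proposition 2.3.2.** For real $a\le b$, put
$$\delta(a,b)=\lim_{\mathcal U}N^{-1}\Delta(\lfloor aN\rfloor\theta,\lfloor bN\rfloor\theta).$$
There is a finite subset of $\mathbb R$ such that $\delta(a,b)=0$ whenever the open interval $(a,b)$ avoids it. In particular, $\delta(0,t)=0$ for some $t>0$.

*Proof.* It suffices to treat one gap index. Write $B_k(t)$ for $B_k(t\theta)$, a matrix over $K\langle t\rangle$ of Gauss norm at most $e^{Ck}$. Redefine
$$\delta(a,b)=(b-a)L-\lim_{\mathcal U}N^{-1}\log\big|B_{\lfloor bN\rfloor-\lfloor aN\rfloor}(\lfloor aN\rfloor)\big|.$$
The expressions under the limit are uniformly Lipschitz in $(a,b)$, up to $O(1/N)$. So $\delta$ is continuous and the convergence is uniform on compact sets. By (2.1.3.1), $\delta\ge0$. We also have $\delta(a,c)\ge\delta(a,b)+\delta(b,c)$, so $\delta$ increases with the interval.

Suppose $a<a'<b<b'$ and $\delta(a,b)=\delta(a',b')=0$. Apply Lemma 2.1.4 to the blocks $X,Y,Z$ corresponding to $(b,b')$, $(a',b)$, $(a,a')$. The left side has rate $(b'-a)L+(b-a')L$. By (2.1.3.1), the second term on the right has rate smaller by at least $\gamma(b-a')$. Since $Y$ has rate at most $(b-a')L$, we conclude that $\delta(a,b')=0$.

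Call $c\in\mathbb R$ a *fold* if $\delta(c-\epsilon,c+\epsilon)>0$ for all $\epsilon>0$. By the previous paragraph, compactness and continuity, $\delta(a,b)=0$ if $(a,b)$ contains no fold. It remains to bound the number of folds.

Let $c_1,\dots,c_e$ be folds, and let $\ell>0$ be less than their mutual distances. There is $\eta>0$ such that $\delta(a,a+\ell)\ge2\eta$ for all $a\in[c_i-2\ell/3,c_i-\ell/3]$ and all $i$. Put $k=\lfloor\ell N\rfloor$ and $q=\lfloor k/4\rfloor$. For $\mathcal U$-almost all $N$, we obtain a set $S$ of integers of size $O(N)$, consisting of $e$ disjoint runs of $q$ consecutive integers, such that
$$|B_k(m)|\le e^{kL-\eta N}\qquad(m\in S).$$
Weierstrass division gives
$$B_k(t)=R(t)\prod_{m\in S}(t-m)+\sum_{m\in S}B_k(m)\prod_{m'\in S\setminus\{m\}}\frac{t-m'}{m-m'},\qquad|R|\le e^{Ck}.$$

Take $t\in\mathbb Z_p$. The first product has absolute value at most $|q!|^e$. In the second product, the run containing $m$ contributes, up to sign, a product of two binomial coefficients, which lies in $\mathbb Z_p$. Each other run contributes an element of $\mathbb Z_p$ divided by $\binom nq$, for some integer $q\le n=O(N)$. By Kummer's theorem, $|\binom nq|\ge1/n$. Lemma 2.3.1 now gives
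$$\exp(kL)\le\max\big\{|q!|^e\exp(Ck),\ O(N^e)\exp(kL-\eta N)\big\}.$$
The second term is eventually too small. Since $\log|q!|\sim-q\log p/(p-1)$, we get $e\le4(p-1)(C-L)/\log p$. ∎

For $\sigma\in\mathbb Z_p^d$, the shifted cocycle $A_m(s+\sigma)$ has the same Lyapunov vectors, because $\mathbb Z^d$ is dense in $\mathbb Z_p^d$. Denote its defect by $\Delta_\sigma$.

**Corollary 2.3.3.** For Haar almost every $\sigma\in\mathbb Z_p^d$,
$$\lim_{k\to\infty}k^{-1}\Delta_\sigma(0,k\theta)=0,\qquad\liminf_{k\to\infty}k^{-1}\Delta_\sigma(-k\theta,k\theta)=0.$$

*Proof.* By Kingman's subadditive ergodic theorem [Kn], $k^{-1}\log|\wedge^jA_{k\theta}(\sigma)|$ converges almost everywhere. So the first limit exists almost everywhere, and it is $0$ by Proposition 2.3.2. By bounded convergence, it also holds in $L^1$. Since $\Delta_\sigma(-k\theta,k\theta)=\Delta_{\sigma-k\theta}(0,2k\theta)$, the second claim follows from Fatou's lemma. ∎

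### 2.4. Splitting over chambers

We now show that a single line controls a whole chamber.

**Hypothesis 2.4.1.** Throughout §2.4, equip $V=K^r$ with the norms $\|v\|_m=|A_m(0)v|$. Put $\|\cdot\|_\xi=\|\cdot\|_{\lfloor\xi\rfloor}$ for $\xi\in\mathbb R^d$, and call this family $\nu$. Fix a chamber $\mathcal C$ for the Lyapunov vectors and a lattice point $\theta$ in its interior. Number the $\lambda_i$ in decreasing order on $\mathcal C$, so that each $L_j$ is linear on $\mathcal C$.

**Remark 2.4.2.** Suppose a basis satisfies $\|v_i\|_m\le e^{\mu_i+\eta}$ for all $i$, and $\|v_1\wedge\dots\wedge v_r\|_m=e^{\sum\mu_i}$. By Cramer's rule, $\|\sum a_iv_i\|_m$ is within a factor $e^{r\eta}$ of $\max|a_i|e^{\mu_i}$. The determinant is known exactly by Proposition 2.1.1, so below it is enough to prove upper bounds.

**Lemma 2.4.3.** Let $a,b\in\mathbb Z^d$ with $b-a=k\theta$ and $k>0$. There is a basis, orthonormal for $\|\cdot\|_a$, such that
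$$\log\|v_i\|_m\le\langle\lambda_i,m-a\rangle+\Delta(a,b)+o(k)$$
for all $m\in\mathbb Z^d$ with $m-a\in\mathcal C$, $b-m\in\mathcal C$ and $|m-a|\le k|\theta|$. The error term is uniform in $a$ and $m$.

*Proof.* Use Smith normal form to choose a basis which is orthonormal for $\|\cdot\|_a$ and orthogonal for $\|\cdot\|_b$, with $\|v_i\|_b$ decreasing. Let $v_i^*$ be the dual basis, and put
$$w=v_1\wedge\dots\wedge v_i,\qquad w^*=v_1^*\wedge\dots\wedge v_{i-1}^*.$$
Up to sign, $v_i$ is the contraction of $w$ with $w^*$, so $\|v_i\|_m\le\|w\|_m\|w^*\|_m$. Proposition 2.1.1 gives
$$\log\|w\|_m\le L_i(m-a)+o(k),\qquad\log\|w^*\|_m\le\log\|w^*\|_b+L_{i-1}(b-m)+o(k).$$
Finally,
$$\log\|w^*\|_b=-\log|\wedge^{i-1}A_{b-a}(a)|\le\Delta(a,b)-L_{i-1}(b-a).$$
Add these inequalities and use linearity on $\mathcal C$. ∎

**Proposition 2.4.4.**

(a) If $\Delta(0,k\theta)=o(k)$ as $k\to+\infty$, then $\nu$ is split on $\mathcal C$.

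(b) In all cases, $\nu$ is asymptotically split on $\mathcal C$.

(c) If $\lim_{\mathcal U}N^{-1}\Delta(-N\theta,N\theta)=0$, then $\nu$ is asymptotically split on $\mathbb R^d$.

*Proof.* Each point of $\mathcal C$ is at bounded distance from a lattice point of $\mathcal C$, so we need only consider lattice points. Since $\theta$ is interior, there is $t>0$ such that $k\theta\pm m\in\mathcal C$ whenever $|m|\le tk$. We take $t$ small.

For (a), put $k_l=2^l$. Let $\mathbf w^l$ be the basis from Lemma 2.4.3 for $(a,b)=(0,k_l\theta)$, with total error $\eta_l=o(k_l)$. Starting from $\mathbf v^{l_0}=\mathbf w^{l_0}$ for a large $l_0$, we construct bases $\mathbf v^l$ satisfying the same estimates with the same $\eta_l$.

Write $v_i^l=\sum_jg_{ij}w_j^{l+1}$, so that $|g_{ij}|\le1$. Evaluating the norm at $m=k_l\theta$ and using Remark 2.4.2, we find
$$\log|g_{ij}|\le k_l\langle\lambda_i-\lambda_j,\theta\rangle+o(k_l).$$
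Define $v_i^{l+1}$ by omitting the terms with $\langle\lambda_j,\theta\rangle>\langle\lambda_i,\theta\rangle$. The remaining $\lambda_j$ are at most $\lambda_i$ on $\mathcal C$, so the estimates hold for $\mathbf v^{l+1}$. Moreover, $\|v_i^{l+1}-v_i^l\|_0\le e^{-\kappa k_l}$ for a fixed $\kappa>0$. Hence the bases stay orthonormal and converge to a basis $\mathbf v$.

For $t$ small and $|m|\le tk_l$, we get
$$\|v_i-v_i^l\|_m\le e^{C|m|-\kappa k_l}\le e^{\langle\lambda_i,m\rangle}.$$
Given $m\in\mathcal C$, take the least $l\ge l_0$ with $|m|\le tk_l$. Then $\log\|v_i\|_m\le\langle\lambda_i,m\rangle+o(|m|)$, which proves (a).

If $p=0$, then (b) follows from (a) and Proposition 2.2.1. If $p>0$, choose $t_0>0$ with $\delta(0,t_0)=0$ by Proposition 2.3.2, and apply Lemma 2.4.3 to $(0,\lfloor t_0N\rfloor\theta)$.

For (c), apply Lemma 2.4.3 to $(-N\theta,N\theta)$. Its range includes all $|m|\le tN$. Rescale the basis vectors to absorb the constants $\langle\lambda_i,N\theta\rangle$, up to a bounded error. ∎

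## 3. Connections over polyannuli

We now attach a cocycle to a connection, and recover the cohomology from it.

**Hypothesis 3.0.1.** For $Q\subseteq\mathbb R^d$, let $T_Q\subseteq\mathbb G_m^{d,\mathrm{an}}$ be the locus where $(\log|x_1|,\dots,\log|x_d|)\in Q$. Throughout §3, let $I\subseteq\mathbb R^d$ be a product of open intervals. Let $X$ be a smooth closed subspace of $T_I$ of pure dimension $n$, with coordinate functions $f_1,\dots,f_d$. Let $(M,\nabla)$ be a vector bundle with connection on $X$.

**Definition 3.0.2.** Put $X_Q=X\cap T_Q$. Let $P\subset I$ be compact and convex; it may be a single point. As $Q$ shrinks through polytopal neighborhoods of $P$, with integral normals and constants in $\Gamma$, the de Rham complexes of $M$ on the affinoids $X_Q$ form a Banach system. Denote its cohomology groups by $H^i(X_P^\dagger,M)$ and $H^i_\natural(X_P^\dagger,M)$.

Let $\sigma\in\mathbb Z_p^d$ if $p>0$, and $\sigma=0$ if $p=0$. The *Kummer twist* $M_\sigma$ is $M$ with the connection $\nabla+\sum\sigma_j\,df_j/f_j$.

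### 3.1. Confining potentials

**Definition 3.1.1.** Let $y$ run over the $2d$ functions $x_j^{\pm1}$. Given real numbers $b_y$ and $\epsilon>0$, let $Q_i$ be the box defined by the inequalities $\log|y|\le b_y+i\epsilon$.

An affinoid $Z\subseteq X_{Q_2}$ is *peripheral* if it is cut out by inequalities of the forms $\log|y|\le b_y\pm\epsilon$ and $\log|y|\ge b_y\pm\epsilon$, among which is $\log|y_0|\ge b_{y_0}+\epsilon$ for some $y_0$. There are finitely many peripheral affinoids.

Given a Laurent polynomial $g$ and an affinoid $Z\subseteq X$, define the complex of Banach $\Lambda$-modules
$$C(Z)=\Lambda\mathbin{\widehat\otimes}\Gamma(Z,\Omega^\bullet\otimes M),\qquad d_s=\nabla+dg+\sum_js_j\frac{df_j}{f_j}.$$

**Lemma 3.1.2.** For any compact $P_0\subset I$, we can choose $b_y,\epsilon\in\Gamma$ and $g$ with the following properties.

(a) The set $P_0$ lies in the interior of $Q_{-1}$, and $Q_2\subset I$.

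(b) The series $\exp(g)$ converges to a unit on $T_{Q_{-1}}$.

(c) The complex $C(Z)$ is acyclic for every peripheral $Z$.

If $p>0$, we may take $g$ to have rational coefficients.

*Proof.* Work inside a fixed closed box in $I$ which contains $P_0$ in its interior. By Lemma 1.3.1, for a generic choice of the $b_y$ the following holds for every set $S$ of functions $y$: the forms $dy$, for $y\in S$, are independent on $X$ wherever $\log|y|=b_y$ for all $y\in S$. By compactness this persists when $|\log|y|-b_y|\le3\epsilon$, for small $\epsilon\in\Gamma$. Move the $b_y$ into $\Gamma$ by at most $\epsilon$. We have then arranged (a), together with:

$(*)$ The forms $dy$, for $y\in S$, are independent at each point of $X_{Q_2}$ where $\log|y|\ge b_y-\epsilon$ for all $y\in S$.

Fix $\varpi\in K$ with $0<|\varpi|<1$, taking $\varpi=p$ if $p>0$. For a large integer $k$ with $|k|=1$, put
$$g=\sum_yc_yy^k,\qquad c_y\in\varpi^{\mathbb Z},\quad\log|c_y|=-kb_y+O(1).$$
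Then $|g|=O(e^{-k\epsilon})$ on $T_{Q_{-1}}$, which gives (b).

For (c), Tate's acyclicity theorem for a Laurent covering reduces us to the following case: there is a set $S\ni y_0$ such that, on $Z$, we have $\log|y|\ge b_y-\epsilon$ for $y\in S$ and $\log|y|\le b_y-\epsilon$ for $y\notin S$. By $(*)$, there is a vector field $\partial$ on $Z$ with $\partial y_0=y_0$ and $\partial y=0$ for the other $y\in S$. Then
$$\partial g=kc_{y_0}y_0^k+\sum_{y\notin S}kc_yy^k\,\frac{\partial y}{y}.$$
The inverse of the first term, and each of the other terms, has Banach norm at most $e^{-k\epsilon+o(k)}$. So $\partial g$ is a unit for large $k$, and its inverse tends to $0$.

Let $\iota$ be contraction with $\partial$. Then $d_s\iota+\iota d_s=\partial g+\mathcal L$, where $\mathcal L$ is a bounded operator independent of $k$. For large $k$, this null-homotopic chain map is invertible, so $C(Z)$ is acyclic. Only finitely many $Z$ occur, so one $k$ works for all. ∎

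### 3.2. The Mellin transform

Fix data as in Lemma 3.1.2, and put $C=C(X_{Q_1})$. The group $\mathbb Z^d$ acts on $C$ by the semilinear chain maps
$$(\varphi_m\omega)(s)=f^{-m}\omega(s-m).$$

**Proposition 3.2.1.** The $\Lambda$-module $\mathcal H=H^n(C)$ is finite free. The projection $C\to\mathcal H[-n]$ is a homotopy equivalence of complexes of Banach $\Lambda$-modules.

*Proof.* Shrink $Q_2$ to $Q_1$ one face at a time. At each step, the two extra terms in the Mayer–Vietoris sequence are peripheral. Hence $C(X_{Q_2})\to C$ is a quasi-isomorphism.

We next show that $H^i(C(X_{Q_2}))=0$ for $i<n$. Let $Z_j\subset T_{Q_2}$ be the disjoint union of the two affinoids $\log|y|\ge b_y+\epsilon$, for $y=x_j^{\pm1}$. Consider the augmented Čech complex
$$E^\bullet=\Big[\mathcal O(T_{Q_2})\to\bigoplus_j\mathcal O(Z_j)\to\bigoplus_{j<l}\mathcal O(Z_j\cap Z_l)\to\cdots\Big],$$
starting in degree $0$. It is the completed tensor product of $d$ two-term complexes in one variable. Each of these is a split injection, as one sees by separating positive and negative powers. So $E^\bullet$ has cohomology only in degree $d$.

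The terms of $E^\bullet$ are flat over the regular ring $\mathcal O(T_{Q_2})$. Over this ring, the module $F=\Gamma(X_{Q_2},\Omega^q\otimes M)$ has projective dimension at most $d-n$. Hence $F\otimes E^\bullet$ is exact in degrees less than $n$. By the open mapping theorem, this remains true after applying $\Lambda\widehat\otimes-$, which amounts to forming null sequences.

As $q$ varies, we get a double complex whose total cohomology vanishes in degrees less than $n$. Its column in Čech degree $0$ is $C(X_{Q_2})$. The other columns are acyclic by Lemma 3.1.2(c). This proves the vanishing.

For finiteness we use the argument of Cartan–Serre and Kiehl [Ki]. Choose generators of $\Gamma(X_{Q_2},\Omega^n\otimes M)$. By the first paragraph, we get a surjection
$$(u,d_s):(\Lambda\widehat\otimes\mathcal O(T_{Q_2}))^e\oplus C^{n-1}\to C^n.$$
The map $u$ factors through restriction to $T_{Q_1}$, so it is a norm limit of maps factoring through finite free $\Lambda$-modules. Surjectivity is an open condition. So there is a surjection $\Lambda^{e'}\oplus C^{n-1}\to C^n$ whose second component is $d_s$. Hence $\mathcal H$ is finitely generated. Also $d_sC^{n-1}$ is closed, because submodules of $\Lambda^{e'}$ are closed.

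The Fitting ideals of $\mathcal H$ are invariant under translation by $\mathbb Z^d$. An element of $\Lambda$ vanishing on a $\mathbb Z^d$-orbit is zero, so each of these ideals is $0$ or $\Lambda$. Thus $\mathcal H$ is projective. It is free by Lütkebohmert's theorem that finite projective modules over a Tate algebra are free [Lu].

Finally, a $K$-Banach space of countable type has a Schauder basis [BGR, §2.7.2]. So every continuous surjection of Banach $\Lambda$-modules onto $C^i$ splits. By descending induction, the exact sequence $0\to C^0\to\dots\to C^n\to\mathcal H\to0$ splits. ∎

**Definition 3.2.2.** We call $\mathcal H$ a *confined Mellin transform* of $M$. In a basis, the action of $\mathbb Z^d$ on $\mathcal H$ is given by a cocycle $A_m$ as in Hypothesis 2.0.1. Let $\lambda_1,\dots,\lambda_r$ be its Lyapunov vectors. Let $\nu_\sigma$ be the family of norms attached to $A_m(s+\sigma)$ in Hypothesis 2.4.1.

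### 3.3. The index formula

**Proposition 3.3.1 (Mellin inversion).** For $P$ compact and convex in the interior of $Q_{-1}$, there are isomorphisms
$$H^{n-a}(X_P^\dagger,M_\sigma)\cong H_a(\mathbb R^d,\nu_\sigma,P),\qquad H^{n-a}_\natural(X_P^\dagger,M_\sigma)\cong H_a^\natural(\mathbb R^d,\nu_\sigma,P).$$

*Proof.* Let $Q\subseteq Q_{-1}$ be a polytope as in Definition 3.0.2. Then $\mathcal O(T_Q)$ consists of the series $\sum a_mx^m$ with $|a_m|e^{h_Q(m)}\to0$. Make it a Banach $\Lambda$-module by letting $s$ act on $x^m$ as $\sigma+m$. The complex
$$C\mathbin{\widehat\otimes}_\Lambda\mathcal O(T_Q)=\Gamma(X_{Q_1},\Omega^\bullet\otimes M)\mathbin{\widehat\otimes}\mathcal O(T_Q)$$
carries the commuting chain automorphisms $\Phi_j=\varphi_{e_j}\otimes x_j$. The automorphism $\Phi_j$ is multiplication by $x_j/f_j$. Form the Koszul complex of the operators $\Phi_j-1$, in degrees $-d,\dots,0$. We compute its total complex in two ways.

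First, the functions $x_j/f_j-1$ form a regular sequence on $X_{Q_1}\times T_Q$, cutting out the graph of $X_Q\to T_Q$. So the chain map $\sum\omega_mx^m\mapsto\sum\omega_mf^m$ gives a quasi-isomorphism to the de Rham complex of $M_\sigma$ on $X_Q$, twisted by $dg$. Multiplication by $\exp(g)$ removes the twist.

Second, by Proposition 3.2.1, the total complex is quasi-isomorphic to the Koszul complex on $\mathcal H\otimes_\Lambda\mathcal O(T_Q)$, shifted by $n$. Write elements of this module as $\sum_mA_m(\sigma)v_m\,x^m$, with $v_m\in K^r$. The convergence condition becomes $\|v_m\|_me^{h_Q(m)}\to0$, and $\Phi_j$ becomes translation by $e_j$. So this Koszul complex is the weighted cellular chain complex of the cubical decomposition of $\mathbb R^d$.

Subdivision maps the latter to the complex of Definition 1.2.2. By acyclic carriers, it is a homotopy equivalence through integral operators preserving each cube, and such operators are bounded.

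All maps are continuous and compatible with shrinking $Q$. This gives the first isomorphism, and Lemma 1.1.2(a) gives the second. ∎

**Theorem 3.3.2.** There is a unique locally finite multiset $\Sigma(M)\subset I$, independent of $\mathcal U$, such that the following hold for every compact convex $P\subset I$ and every $\sigma$.

(a) The spaces $H^i_\natural(X_P^\dagger,M_\sigma)$ are finite-dimensional over $K^\natural$, and
$$\sum_i(-1)^i\dim H^i_\natural(X_P^\dagger,M_\sigma)=(-1)^n\,\#(\Sigma(M)\cap P).$$

(b) If the spaces $H^i(X_P^\dagger,M_\sigma)$ are finite-dimensional, they satisfy the same formula.

(c) If $p=0$, the spaces $H^i(X_P^\dagger,M)$ are finite-dimensional.

For any confined Mellin transform, $\Sigma(M)$ agrees with $\{-\lambda_1,\dots,-\lambda_r\}$ in the interior of $Q_{-1}$.

*Proof.* Fix a confined Mellin transform. For $P$ in the interior of $Q_{-1}$, Propositions 3.3.1 and 2.4.4(b) and Corollary 1.2.4 give (a), with the multiset $\{-\lambda_i\}$. Taking $P$ to be a point shows that the multiplicities there do not depend on the choices made. Since $P_0$ in Lemma 3.1.2 is arbitrary, these multisets glue to a locally finite multiset in $I$.

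Part (b) follows from Lemma 1.1.2(b). For (c), use Propositions 2.2.1 and 2.4.4(a) in place of Proposition 2.4.4(b). ∎

**Theorem 3.3.3.** Assume $p>0$. For Haar almost every $\sigma\in\mathbb Z_p^d$, the following holds for all compact convex $P\subset I$:
$$H^i(X_P^\dagger,M_\sigma)=0\quad(i\ne n),\qquad\dim_KH^n(X_P^\dagger,M_\sigma)=\#(\Sigma(M)\cap P).$$

*Proof.* Countably many confined Mellin transforms suffice for all $P$, so we may fix one. Choose a lattice point $\theta$ inside each of its finitely many chambers. Let $\sigma$ satisfy Corollary 2.3.3 for all of these.

By Propositions 3.3.1 and 2.4.4(a) and Corollary 1.2.4, $H^*(X_P^\dagger,M_\sigma)$ is finite-dimensional. By Lemma 1.1.2(b), we may compute its dimensions using any nonprincipal ultrafilter. Choose one along which $N^{-1}\Delta_\sigma(-N\theta,N\theta)\to0$ for one of our $\theta$. Now apply Proposition 2.4.4(c), and Lemma 1.2.3 with $\tau=\mathbb R^d$. ∎

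**Remark 3.3.4.** Suppose $X=T_I$ and $d=1$. Where the index formula of [PP] applies, it expresses the same Euler characteristic through the slopes of the total height of the convergence polygon. In that case $\Sigma(M)$ is the multiset of break points of this function, counted with the change of slope.

## 4. Dagger spaces

We finish with the global statements. For dagger spaces and their coherent sheaves, see [G1].

### 4.1. Finiteness

**Definition 4.1.1.** Let $U$ be a smooth quasi-compact separated dagger space over $K$, and let $M$ be a vector bundle with connection on $U$. A dagger affinoid algebra is an inductive limit of affinoid algebras, and its morphisms respect this structure. So the Čech–de Rham complex of a finite affinoid covering is a Banach system. This defines $H^i(U,M)$, $\overline H{}^i(U,M)$ and $H^i_\natural(U,M)$.

The first of these is the usual de Rham cohomology, and the second is its maximal Hausdorff quotient. By Lemma 1.1.2(a), asymptotic cohomology is independent of the covering.

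**Theorem 4.1.2.** For every $U$ and $M$ as above, the following hold.

(a) The spaces $H^i_\natural(U,M)$ are finite-dimensional over $K^\natural$. They equal $H^i(U,M)\otimes_KK^\natural$ if $H^*(U,M)$ is finite-dimensional.

(b) The spaces $\overline H{}^i(U,M)$ are finite-dimensional over $K$. In particular, $H^i(U,M)$ is finite-dimensional as soon as it is Hausdorff.

(c) If $p=0$, the spaces $H^i(U,M)$ are finite-dimensional over $K$.

*Proof.* By Lemma 1.1.2(b,c), it suffices to prove (c) and the finiteness in (a). By the Čech spectral sequence, we may assume that $U$ is affinoid of pure dimension. Embed it as a closed subspace of the dagger unit polydisc, with coordinates $t_1,\dots,t_e$. Both $U$ and $M$ extend to a slightly larger polydisc, with $U$ remaining smooth.

At each point, either $|t_j|=1$ or $|t_j-1|=1$. So $U$ is covered by the affinoids
$$|t_1-c_1|=\dots=|t_e-c_e|=1\qquad(c\in\{0,1\}^e).$$
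Consider any intersection of these, and let $f_1,\dots,f_d$ be the functions $t_j-c_j$ occurring in its definition. Each $t_j$ equals some $f_i$ or $f_i+1$. Hence, for a small box $I$ about $0$, the map $f$ identifies a neighborhood of the intersection with a smooth closed subspace $X$ of $T_I$. The intersection itself is $X_{\{0\}}^\dagger$. Now apply Theorem 3.3.2 and the Čech spectral sequence again. ∎

**Remark 4.1.3.** Take $U$ to be the generic fibre of a weakly complete lift of a smooth affine variety of characteristic $p$. Then Theorem 4.1.2 applies to the rigid cohomology of every overconvergent isocrystal on that variety, with no Frobenius structure and no condition on exponents.

The individual asymptotic Betti numbers may depend on $\mathcal U$. For instance, consider $x\,d/dx+\alpha$ on the unit circle, with $\alpha\in\mathbb Z_p$. If there are integers $m_N$ with $\lim_{\mathcal U}m_N/N=0$ such that $(\alpha+m_N)$ has negative rate, the Betti numbers are $(1,1)$. Otherwise they are $(0,0)$. So a Liouville exponent behaves either as an integer or as a non-Liouville number.

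### 4.2. Algebraic connections

Throughout §4.2, assume $p>0$. We relate the hypothesis of Proposition 2.4.4(a) to the classical theory of exponents.

**Lemma 4.2.1.** Take a cocycle with its norms as in Hypothesis 2.4.1, and let $\theta\in\mathbb Z^d$. For an open interval $J$, let $W_J$ be the Fréchet space of sequences $(v_k)_{k\in\mathbb Z}$ in $V$ with $\|v_k\|_{k\theta}e^{ck}\to0$ for all $c\in J$. Let $\Phi$ be the shift on $W_J$.

Suppose that each $c$ in a dense subset of $\mathbb R$ lies in arbitrarily small intervals $J$ for which $W_J/(\Phi-1)W_J$ is finite-dimensional. Then $\Delta(0,k\theta)=o(k)$ as $k\to+\infty$.

*Proof.* Fix such a $c$ and such a $J$, of length less than $\epsilon$. Put $|(v_k)|_c=\sup_k\|v_k\|_{k\theta}e^{ck}$. Since its image has finite codimension, $\Phi-1$ is open onto its image. So there are $c_1,c_2\in J$ such that each $w$ in the image has a preimage $u$ with $|u|_c=O(\max_i|w|_{c_i})$.

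Given $v\in V$ and $k>0$, let $u_0$ equal $v$ on $[0,k)$ and $0$ elsewhere. Put $w=(\Phi-1)u_0$; its nonzero entries are $\pm v$, at $0$ and $k$. Then $u-u_0$ is a constant sequence in $W_J$. Such sequences form a finite-dimensional space, and the entry of $u-u_0$ at $-1$ is that of $u$. Hence $|u_0|_c=O(|u|_c)$. That is, uniformly in $v$ and $k$,
$$\|v\|_{m\theta}e^{cm}=O\big(e^{\epsilon k}\max\{\|v\|_0,\|v\|_{k\theta}e^{ck}\}\big)\qquad(0\le m\le k).$$

The numbers $k^{-1}\log(\|v\|_0/\|v\|_{k\theta})$ lie in a fixed compact interval. Choose $c$ within $\epsilon$ of this number, from a finite list depending only on $\epsilon$. Since $\epsilon$ is arbitrary, we obtain, uniformly in $v\neq0$,
$$\log\|v\|_{m\theta}\le(1-m/k)\log\|v\|_0+(m/k)\log\|v\|_{k\theta}+o(k).$$

Apply this to a basis which is orthonormal for $\|\cdot\|_0$ and orthogonal for $\|\cdot\|_{k\theta}$, with $\|v_i\|_{k\theta}=e^{k\mu_i}$. By Remark 2.4.2, for $0\le m\le k$ the norm $\|\sum a_iv_i\|_{m\theta}$ is within a factor $e^{o(k)}$ of $\max|a_i|e^{m\mu_i}$. In the notation of Proposition 2.3.2, it follows that
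$$\delta(a,b)=(b-a)\,\delta(0,1)\qquad(0\le a\le b\le1).$$
That proposition forces $\delta(0,1)=0$. This holds for every nonprincipal ultrafilter, so the claim follows. ∎

**Definition 4.2.2.** An algebraic connection $\mathcal N$ on a dense open subset of $\mathbb G_m$ is *non-Liouville* if the following holds. On each open annulus $T_J$ which avoids the singularities and on which $\mathcal N$ has a spectral decomposition, the Robba component has $p$-adic non-Liouville exponents. These terms are as in [K15, §§3.4, 3.7].

By [K15, Proposition 3.6.3, Lemma 3.7.3], a spectral decomposition exists on all small annuli about any radius outside a locally finite set. On such an annulus, a non-Liouville connection has finite-dimensional $H^1$ by [K15, Lemma 3.7.6].

**Theorem 4.2.3.** Let $X$ be a smooth closed subvariety of $\mathbb G_m^d$ of pure dimension $n$, with an algebraic connection $(M,\nabla)$. Let $P\subset\mathbb R^d$ be compact and convex. There are a Laurent polynomial $g$ over $\mathbb Q$ and finitely many $\theta\in\mathbb Z^d\setminus\{0\}$ with the following property.

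Suppose that, for each of these $\theta$, the Gauss–Manin connection of $(M,\nabla+dg)$ in degree $n-1$ along $f^\theta:X\to\mathbb G_m$ is non-Liouville. Then $H^*(X_P^\dagger,M)$ is finite-dimensional.

*Proof.* Take $g$ from Lemma 3.1.2 with $P_0=P$, and one nonzero lattice point $\theta$ inside each chamber of the confined Mellin transform $\mathcal H$. By Propositions 3.3.1 and 2.4.4(a) and Corollary 1.2.4, it suffices to check the hypothesis of Lemma 4.2.1 for each $\theta$.

Put $y=f^\theta$. Let $\mathcal N$ be the top cohomology of the algebraic complex $\Gamma(X,\Omega^\bullet\otimes M)[s]$, with differential $\nabla+dg+s\,dy/y$. Let $x$ act on it by $\omega(s)\mapsto y\,\omega(s+1)$, and let $-\partial_xx$ act as $s$. By the graph construction, $\mathcal N$ is the top cohomology of the $\mathcal D$-module direct image along $y$. It is holonomic [HTT, Theorem 3.2.3], and on a dense open subset it is the Gauss–Manin connection in the statement.

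Let $\mathcal H_\theta$ be the base change of $\mathcal H$ along $\Lambda\to K\langle s\rangle$, $s_j\mapsto\theta_js$. Algebraic forms are dense among the forms on $X_{Q_1}$. So the image of $\mathcal N\to\mathcal H_\theta$ generates a dense $K\langle s\rangle$-submodule, which must be all of $\mathcal H_\theta$. Letting $s$ act on $\mathcal O(T_J)$ as $x\partial_x$, we get a surjection
$$\mathcal N\otimes_{K[s]}\mathcal O(T_J)\to\mathcal H_\theta\otimes_{K\langle s\rangle}\mathcal O(T_J)=W_J.$$
It intertwines $x^{-1}\otimes x$ with $\Phi$. The coinvariants of the source are the cokernel of $\partial_x$ on $\mathcal N\otimes_{K[x^{\pm1}]}\mathcal O(T_J)$, that is, $H^1(T_J,\mathcal N)$. By Definition 4.2.2, this is finite-dimensional for all small $J$ about any point outside a locally finite set. ∎

**Corollary 4.2.4.** Take $K=\mathbb C_p$, and suppose that every connection on a dense open subset of $\mathbb G_m$ over $\overline{\mathbb Q}$ is non-Liouville. Let $Y\subseteq\mathbb A^e$ be a smooth closed subvariety over $\overline{\mathbb Q}$, and let $M$ be an algebraic connection on $Y$ over $\overline{\mathbb Q}$. Then $M$ has finite-dimensional de Rham cohomology on the intersection of $Y$ with the dagger unit polydisc.

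*Proof.* The covering in the proof of Theorem 4.1.2 reduces the claim to Theorem 4.2.3, for subvarieties of tori defined over $\overline{\mathbb Q}$. The Gauss–Manin connections appearing there are also defined over $\overline{\mathbb Q}$. ∎

**Remark 4.2.5.** Theorem 4.2.3 tests finiteness by pushing forward to curves. We do not know whether, for an arbitrary connection, it can also be tested by restricting to curves.
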